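\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks,colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Evc}{E_{\mathrm{VC}}}
\newcommand{\FJh}{\ensuremath{\mathrm{FJC}_\infty}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Calk}{Calk}
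\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Isomorphism Conjecture with Coefficients in Higher Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that for groups of finite cohomological dimension the $K$-theoretic
Isomorphism Conjecture with coefficients in additive categories implies the
conjecture with coefficients in arbitrary stable $\infty$-categories, for every
finitary localizing invariant. With finite wreath products the same is true for
groups of finite virtual cohomological dimension.
\end{abstract}

\maketitle

\section*{Introduction}

This paper shows that, for finite dimensional groups, the additive form of the
Isomorphism Conjecture of Farrell and Jones \cite{FJ,BR} already contains its
higher categorical form. Here is the precise result.

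\begin{thm}\label{main}
Let $G$ be a group of finite cohomological dimension which satisfies the
$K$-theoretic Isomorphism Conjecture with coefficients in every additive category.
Then the assembly map
$$\colim_{G/V,\ V\text{ virtually cyclic}} E(\cC_{hV})\longrightarrow E(\cC_{hG})$$
is an equivalence for every small idempotent complete stable $\infty$-category
$\cC$ with $G$-action and every finitary localizing invariant $E$, in particular
for $E=K$. The same holds if $G$ has finite virtual cohomological dimension and
satisfies the hypothesis with finite wreath products.
\end{thm}

\begin{rem}
The conjecture with coefficients in $\infty$-categories is due to Bunke, Kasprowski
and Winges \cite{BKW}. They proved it for many groups by carrying the geometric
proofs of the additive case over to the new setting, as had been done for
$A$-theory in \cite{ELPUW}. Theorem \ref{main} uses only the statement of the
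additive case, however it was obtained. For example, it applies to the theorem of
Farrell and Wu \cite{FW} on Baumslag-Solitar groups, proved independently in
\cite{GMR}. For those groups the case $E=K$ can also be reached by combining
\cite{BKW} with the argument of \cite{FW}.
\end{rem}

We write FJC for the $K$-theoretic conjecture with coefficients in additive
categories, FJCw for its version with finite wreath products, and \FJh{} for the
$K$-theoretic conjecture with coefficients in stable $\infty$-categories. The last
one contains FJC, and it also covers coefficients such as periodic ring spectra.
One cannot reach these by building them out of rings, since localizing motives are
not generated by connective ring spectra \cite[Theorem 7.1]{E1}, \cite{LS}.
What we prove is slightly more general than Theorem \ref{main}.

\begin{thm}\label{general}
Suppose that $G$ has a finite dimensional classifying space for proper actions and
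that its finite subgroups have bounded order. If $N_G(L)/L$ satisfies FJC for every
finite subgroup $L$, including $L=1$, then $G$ satisfies \FJh.
\end{thm}

The idea is to change the coefficients by attaching cells and to compute the effect
on $K$-theory. Killing negative homotopy groups in this way takes care of
$\Z$-linear coefficients, and Dundas' descent theorem then gives connective
coefficients. These two steps work for every group. What remains are categories with a
bounded $t$-structure, which we compare with the derived category of their heart.
Barwick's theorem of the heart \cite{Ba} does not apply to the crossed products,
as they need not have a bounded $t$-structure. Its conclusion even fails for
$G=\Z^d$ in degree $d-3$, by Efimov's example in degree $-3$ \cite{E2}. We show that
for torsion-free $G$ it does hold above the dimension of $G$, and a Calkin
construction moves every class into that range. Torsion is handled by induction over
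the groups $N_G(L)/L$.

Our formula for attaching cells is modelled on work of Waldhausen \cite{Wa} and of
Land and Tamme \cite{LT}. We rely on the d\'evissage theorem of Burklund and Levy
\cite{BL}, and on Efimov's rigidity theorem \cite{E1} to pass from $K$ to other
invariants. We do not know whether the dimension hypothesis can be removed, and we
do not prove FJC itself for any new group.

\section{Inheritance Properties and Results on $K$-theory}

We first fix notation and collect the known results that we use. Category means
$\infty$-category, but additive, abelian and dg categories are the ordinary ones.
Gradings are homological unless we say otherwise. A \emph{$G$-category} is a small
idempotent complete stable category $\cC$ with a $G$-action, and $\cC_{hH}$ is the
colimit over $BH$ among such categories. Exact sequences are Verdier sequences up to
idempotent completion. A finitary localizing invariant takes values in a presentable
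stable category, sends exact sequences to cofiber sequences and preserves filtered
colimits. The letter $K$ stands for nonconnective $K$-theory.

For a compactly generated stable category $\cM$, let $K(\cM)$ be the $K$-theory of
its compact objects. A functor is \emph{continuous} if it preserves colimits. All
monads are assumed continuous. For a monad $B$ on $\cM$ put
$$\bar B=\cofib(\id\to B),\qquad \Phi(B)=\cofib\big(K(\cM)\to K(\Mod B)\big).$$
Recall that a conservative continuous right adjoint is monadic.

If $M$ is a functor from the orbit category of $G$ to spectra and $X$ is a $G$-CW
complex, let $W_X(M)$ be the cofiber of the assembly map $H^G(X;M)\to M(G/G)$. We
write $W_X(\cC)$ when $M(G/H)=K(\cC_{hH})$. We omit $X$ when it is the classifying
space $\Evc G$ for virtually cyclic subgroups. Thus \FJh{} says that $W(\cC)=0$ for
all $\cC$. FJC says that $W(\cC)=0$ whenever $\cC$ is generated by a $G$-invariant
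set of objects whose mapping spectra are discrete. Indeed, these are the categories
of perfect complexes over additive categories with $G$-action; see \cite{BCKW,BKW}.

\begin{prop}\label{known}
(1) We have $\Ind(\cC_{hH})\simeq\Ind(\cC)^{hH}$. The category $\cC_{hH}$ is
generated by the objects of $\cC$, with mapping spectra
$\bigoplus_{h\in H}\map(c,hc')$. Each $W_X$ sends exact sequences of $G$-categories
to cofiber sequences and preserves filtered colimits.\\
(2) Let $\Calk\cC$ be the idempotent completion of $\Ind(\cC)^{\omega_1}/\cC$. Then
$W_X(\Calk\cC)\simeq\Sigma W_X(\cC)$, naturally in $X$.\\
(3) FJC passes to subgroups. FJCw implies FJC, and passes to subgroups and to
overgroups of finite index.\\
(4) Let $\cD$ be a small stable category with a bounded $t$-structure. Let $P$ be a
monad on $\Ind\cD$ such that $\bar P$ sends the heart of $\cD$ into
$(\Ind\cD)_{\le-1}$. Then $\pi_j\Phi(P)=0$ for $j\ge0$. If the heart is Noetherian,
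then $\Phi(P)=0$.\\
(5) Let $\cT$ have a bounded $t$-structure with heart $\cS$. There is a natural
$t$-exact functor $D^b(\cS)\to\cT$ which is the identity on hearts. For
$s,s'\in\cS$, the cofiber of $\map_{D^b(\cS)}(s,s')\to\map_{\cT}(s,s')$ has homotopy
only in degrees $\le-2$.\\
(6) Let $A$ be a connective ring spectrum and $n\ge1$. The total fiber of the cube
$I\mapsto K(A\otimes\Z^{\otimes I})$, $I\subset\{1,\dots,n\}$, is $n$-connective. Here
tensor products are over the sphere spectrum.\\
(7) Let $\mathcal U$ be the universal finitary localizing invariant. Its target is
symmetric monoidal with compact unit $\mathbf 1$, and
$\map(\mathbf 1,\mathcal U(\cD))\simeq K(\cD)$. If
$\map(\mathbf 1,N\otimes\mathcal U(\cD))=0$ for all $\cD$, then $N=0$.
\end{prop}

Part (1) is standard. The formula for mapping spectra shows that $(-)_{hH}$ preserves
fully faithful functors, and hence exact sequences. Part (2) follows from the
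equivariant swindle $x\mapsto\bigoplus_{\mathbb N}x$ on $\Ind(\cC)^{\omega_1}$. For (3)
see \cite{BR} and \cite[Section 2.3]{We}. Part (4) is \cite[Theorem 1.3 and Sections
3.2, 3.3]{BL}; note that $K_{-1}$ vanishes on both sides. The functor in (5) comes from
the universal property of $D^b$ \cite{BCKW,Kl}. It is bijective on $\mathrm{Ext}^0$ and
$\mathrm{Ext}^1$ and injective on $\mathrm{Ext}^2$ \cite[3.1.17]{BBD}. For connective
$K$-theory (6) is due to Dundas \cite{Du}; see \cite{DR}. The negative $K$-groups
depend only on $\pi_0A$, so they are constant on the cube. The first sentence of (7) is
from \cite{BGT,BGT2}. The second holds because the target is rigid \cite{E1}, and hence
self-dual under the pairing $\map(\mathbf 1,-\otimes-)$.

We also need a construction of Ramzi, Sosnilo and Winges \cite{RSW}, which follows
Neeman \cite{Ne} and Klemenc \cite{Kl}.

\begin{lem}\label{acyclic}
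For every $G$-category $\cC$ there is an exact sequence of $G$-categories
$\cT\to\cP\to\cC$ with the following properties. The category $\cP$ is generated by a
$G$-invariant set of objects with connective mapping spectra, and $\cT$ has a
$G$-invariant bounded $t$-structure.
\end{lem}

\begin{proof}
Let $\cP$ consist of the compact objects among the additive presheaves of spectra on
$\cC$. It is generated by the presheaves $y(c)=\tau_{\ge0}\map(-,c)$. For a cofiber
sequence $a\to b\to c$, the total cofiber of $y(a)\to y(b)\to y(c)$ is the discrete
presheaf $\mathrm{coker}(\pi_0y(b)\to\pi_0y(c))$. Let $\cT$ be the thick subcategory
generated by these. Its right orthogonal consists of the exact presheaves, which form
$\Ind\cC$. This gives the exact sequence.

The generators of $\cT$ are exactly the finitely presented modules over the homotopy
category of $\cC$. That category has weak kernels, so these modules are closed under
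kernels, cokernels and extensions. Hence $\cT$ consists of the bounded presheaves with
finitely presented homotopy, and the pointwise $t$-structure restricts to it.
\end{proof}

\section{Attaching cells}

Let $\cM$ and $\cN$ be compactly generated stable categories, and let $F:\cN\to\cM$
have a continuous right adjoint $U$. Let $V:\cM\to\cN$ be continuous and let
$\eta:V\to U$ be a natural transformation. Define $\cM\langle\eta\rangle$ to be the
category of objects $x\in\cM$ equipped with a null-homotopy of $\eta_x:Vx\to Ux$. We
say that it is obtained from $\cM$ by \emph{attaching a cell with base $\cN$}.

Such a null-homotopy is the same as a retraction of $x\to\cofib(FVx\to x)$. Hence
$\cM\langle\eta\rangle=\Mod T$, where $T$ is the free monad on the pointed functor
$\id\to\cofib(FV\to\id)$. In particular $T$ is the colimit of its James filtration
$\id=T_0\to T_1\to\cdots$, where
\begin{equation}\label{james}
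T_1=\cofib(FV\to\id),\qquad T_k/T_{k-1}\simeq(\Sigma FV)^k .
\end{equation}
We write $F_T$ and $U_T$ for the free and the forgetful functor.

\begin{lem}\label{cell}
(1) There is a monad $P$ on $\cN$ with $\bar P\simeq VF$ and
$\Phi(T)\simeq\Sigma\Phi(P)$.\\
(2) There is a cofiber sequence $F_TU_T\to\id\to F_TF\,\Sigma^2VU_T$ of endofunctors of
$\cM\langle\eta\rangle$.
\end{lem}

\begin{proof}
Let $q:U\to C$ be the cofiber of $\eta$. Let $\cQ$ be the category of triples
$(x,u,r)$ with $x\in\cM$, $u\in\cN$ and $r:Cx\to u$. The two projections from $\cQ$ are
continuous and jointly conservative. They have the fully faithful left adjoints
$$\alpha x=(x,Cx,\id),\qquad \beta u=(0,u,0),$$
and $\map(\alpha x,\beta u)=0$. So $\cQ$ is compactly generated, and $\alpha,\beta$
induce an equivalence $K(\cM)\oplus K(\cN)\simeq K(\cQ)$.

The continuous functor $\zeta^R(x,u,r)=\fib(rq:Ux\to u)$ has the left adjoint
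$\zeta=\cofib(\beta\to\alpha F)$. Let $\cZ\subset\cQ$ be the localizing subcategory
generated by the image of $\zeta$. It is generated by compact objects of $\cQ$, and
$\cZ=\Mod P$ for $P=\zeta^R\zeta$. Its right orthogonal consists of the triples for
which $rq$ is invertible. Such a triple is an object $x$ with a retraction of $q_x$, so
this orthogonal is $\cM\langle\eta\rangle$. The localization
$\lambda:\cQ\to\cM\langle\eta\rangle$ satisfies $\lambda\alpha=F_T$, and we get a
cofiber sequence
$$K(\cZ)\to K(\cQ)\to K(\cM\langle\eta\rangle).$$
Thus $\Phi(T)$ is the cofiber of $K(\cZ)\to K(\cQ)/K(\cM)\simeq K(\cN)$. By additivity,
precomposing this map with $\zeta:K(\cN)\to K(\cZ)$ gives $-\id$. Hence
$\Phi(T)\simeq\Sigma\Phi(P)$.

We have $\zeta^R\alpha=V$ and $\zeta^R\beta=\Sigma^{-1}$, so there is a cofiber sequence
$VF\to P\to\id$. The composite $\id\to P\to\id$ is adjoint to the boundary map
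$\zeta\to\Sigma\beta$. As $\map(\alpha Fu,\beta u')=0$, this composite is an
equivalence. So $\bar P\simeq VF$, which proves (1).

For (2), regard $y\in\cM\langle\eta\rangle$ as a triple $(x,Ux,r)$ with $rq=\id$. The
counit $\alpha x\to y$ has cofiber $\beta(\cofib r)$, and
$\cofib r\simeq\Sigma\cofib q_x\simeq\Sigma^2Vx$. Now apply $\lambda$, and note that
$\lambda\beta\simeq\lambda\alpha F=F_TF$ because $\lambda\zeta=0$.
\end{proof}

For the rest of this section let $\cN$ be the ind-completion of a small stable category
with a bounded $t$-structure. Then $\cN_{\le0}$ is closed under filtered colimits and
$\bigcap_m\cN_{\le-m}=0$. A \emph{category over $\cN$} is a compactly generated stable
category $\cM$ with an adjunction $F\dashv U$ as above, such that $U$ is conservative
and $UF$ preserves $\cN_{\le0}$. Put $\cM_{\le m}=U^{-1}(\cN_{\le m})$. We use three terms.

\begin{itemize}
\item A continuous functor $\cM\to\cM'$ between categories over $\cN$ has
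\emph{degree $\le m$} if it sends $\cM_{\le0}$ into $\cM'_{\le m}$.
\item A monad $B$ on $\cM$ is \emph{$n$-coconnective} if $\bar B$ has degree $\le-n$.
\item $\cM$ has \emph{dimension $\le d$} if $\id_{\cM}$ has a finite filtration with
quotients $FV_i$, where each $V_i:\cM\to\cN$ has degree $\le d$.
\end{itemize}

Bounds on degrees add under composition. They are preserved by extensions and by
filtered colimits. The modules over a monad of degree $\le0$ again form a category
over $\cN$.

\begin{lem}\label{step}
Let $\cM$ have dimension $\le d$, and let $n\ge1$. Let $J:\cM\to\cM$ have degree
$\le-n-1$, and attach a cell with base $\cM$ along a transformation $\eta:J\to\id$.\\
(1) The monad $T$ is $n$-coconnective, and $\cM\langle\eta\rangle$ has dimension $\le d$.\\
(2) If $n\ge d$, then $\pi_j\Phi(T)=0$ for $j>0$.
\end{lem}

\begin{proof}
(1) The first claim follows from \eqref{james}. By Lemma \ref{cell} (2), the identity of
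$\cM\langle\eta\rangle$ is an extension of $F_TU_T$ and $F_T\Sigma^2JU_T$. Insert the
filtration of $\id_{\cM}$ to the right of $F_T$. The quotients are $F_TF\circ V_iU_T$ and
$F_TF\circ V_i\Sigma^2JU_T$, and $\Sigma^2J$ has degree $\le0$.

(2) Compose the filtration of $\id_{\cM}$ with $J$. This gives
$0=J_0\to\dots\to J_s=J$ with $J_i/J_{i-1}=FV_iJ$. Each $J_i$ has degree
$\le d-n-1\le-1$. Let $\cM_i=\Mod T^{i}$ be obtained from $\cM$ by attaching a cell along
$J_i\to\id$. By \eqref{james} the monad $T^{i}$ has degree $\le0$.

For an object of $\cM_{i-1}$ with underlying object $x$, the given null-homotopy induces
a natural map $FV_iJx\to x$, that is, a natural map $V_iJx\to Ux$. To extend the
null-homotopy over $J_ix$ is to give a null-homotopy of this map. So $\cM_i$ is obtained
from $\cM_{i-1}$ by attaching a cell with base $\cN$. By Lemma \ref{cell} (1), the
cofiber of $K(\cM_{i-1})\to K(\cM_i)$ is $\Sigma\Phi(P)$ for a monad $P$ on $\cN$ with
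$\bar P=V_iJT^{i-1}F$. This functor has degree $\le-1$. By Proposition \ref{known} (4),
$\Sigma\Phi(P)$ has no homotopy in positive degrees. Finally $\Phi(T)$ is an iterated
extension of these cofibers.
\end{proof}

\begin{prop}\label{devissage}
Let $\cM$ have dimension $\le d$, and let $B$ be an $n$-coconnective monad on $\cM$ with
$n\ge2$. Then $\pi_j\Phi(B)=0$ for $j>\max(d-n,0)$.
\end{prop}

\begin{proof}
We first build $\Mod B$ from $\cM$ by attaching cells. The functor $J=\fib(\id\to B)$ has
degree $\le-n-1$. Attach a cell along $J\to\id$ and call the result $\cM_1=\Mod T$. Here
$T$ is the free monad on the pointed functor $B$, so there is a map of monads $T\to B$
which is the identity on $T_1=B$. Its cofiber $D\simeq\Sigma(T/T_1)$ has degree $\le1-2n$
by \eqref{james}.

Now $\Mod B$ is the category of modules over the monad $B_1=B\otimes_T-$ on $\cM_1$. The
bar construction filters $U_T\bar B_1$ with quotients $D(\Sigma\bar T)^kU_T$, $k\ge0$. So
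$\bar B_1$ has degree $\le1-2n\le-n-1$. By Lemma \ref{step} (1) we can iterate. We obtain
categories $\cM=\cM_0\to\cM_1\to\cdots$ of dimension $\le d$, and $(n+k)$-coconnective
monads $B_k$ on $\cM_k$ with $\Mod B_k=\Mod B$. Each $\cM_{k+1}$ arises from $\cM_k$ by
attaching a cell along $\Sigma^{-1}\bar B_k\to\id$.

Let $T^{(k)}$ be the monad of $\cM\to\cM_k$. The cofiber of $T^{(k)}\to B$ has degree
$\le-n-k$. So $\colim_kT^{(k)}\to B$ is an equivalence on $\cM_{\le0}$, which contains a
set of compact generators. Hence the compact objects of $\Mod B$ form the colimit of those
of the $\cM_k$. It is therefore enough to prove the stated vanishing for each
$$\Phi_k=\cofib\big(K(\cM_k)\to K(\cM_{k+1})\big).$$

If $n\ge d$, this is Lemma \ref{step} (2). For $n<d$ we use descending induction on $n$,
for all $\cM$ at once. By Lemma \ref{cell} (1) with base $\cM_k$, we have
$\Phi_k\simeq\Sigma\Phi(P)$ for a monad $P$ on $\cM_k$ with
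$\bar P\simeq\Sigma^{-1}\bar B_k$. This monad is $(n+1)$-coconnective. So
$\pi_j\Phi(P)=0$ for $j>d-n-1$, and $\pi_j\Phi_k=0$ for $j>d-n$.
\end{proof}

\section{Proof of the main theorem}

By Lemma \ref{acyclic} we have to treat two kinds of coefficients, those with connective
generators and those with a bounded $t$-structure. We compare both with $\Z$-linear
$G$-categories, by which we mean that the category and the action are $\Z$-linear.

\begin{prop}\label{linear}
Let $G$ be any group satisfying FJC. Then $W(\cC)=0$ for every $\Z$-linear
$G$-category $\cC$.
\end{prop}

\begin{proof}
Say that $Y\in D(\Z)$ has \emph{amplitude $\le0$} if $Y\otimes_\Z A$ has no homotopy in
positive degrees for every abelian group $A$. This property is preserved by tensor
products, extensions, filtered colimits and $\Sigma^{-1}$.

\emph{Step 1.} Suppose that $\cC$ has a $G$-invariant set of generators whose mapping
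complexes have amplitude $\le0$. List all the elements of negative degree
$$\eta_i\in\pi_{-n_i}\map(c_i,a_i),\qquad n_i\ge1,\quad i\in I_0,$$
where $c_i$ and $a_i$ are generators. Index their translates by the free $G$-set
$I=G\times I_0$. Put $\cM=\Ind\cC$ and $\cN=D(\Z)^I$, and define
$$Fu=\bigoplus_{i\in I}c_i\otimes_\Z u_i,\qquad (Ux)_i=\map(c_i,x),\qquad
(Vx)_i=\Sigma^{-n_i}\map(a_i,x).$$
Composition with the $\eta_i$ defines $\eta:V\to U$. These data are $\Z$-linear, and they
are $G$-equivariant because $I$ is free. So the compact objects of
$\cM\langle\eta\rangle$ form a $\Z$-linear $G$-category $\cC'$. It is generated by the
images of the generators of $\cC$, and every $\eta_i$ becomes zero in it.

By \eqref{james}, the mapping complex $\map(c,Tc')$ between two generators of $\cC'$ is
filtered with quotients $\map(c,(\Sigma FV)^kc')$. These are sums of tensor products of
the old mapping complexes, shifted by the numbers $1-n_i\le0$. So the new mapping
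complexes again have amplitude $\le0$.

For a subgroup $H$ we have $\cM\langle\eta\rangle^{hH}=\cM^{hH}\langle\eta\rangle$, where
the cell has base $\cN^{hH}=D(\Z)^{H\backslash I}$. The compact objects of this base have
a bounded $t$-structure with Noetherian heart. By the assumption on amplitudes, $VF$ sends
the heart into degrees $\le-1$. Lemma \ref{cell} (1) and Proposition \ref{known} (4) give
$K(\cC_{hH})\simeq K(\cC'_{hH})$. Hence $W(\cC)\simeq W(\cC')$.

Repeat the construction countably often and pass to the colimit. There the generators
have discrete mapping spectra. So $W(\cC)=0$ by FJC.

\emph{Step 2.} In general $\cC=\Perf R$ for a small dg category $R$ with a strict
$G$-action and degreewise free morphism complexes. To see this, model $\Z$-linear
categories by dg categories \cite{Co}, rectify the action \cite[1.3.4.25]{Lu} and apply a
functorial cofibrant replacement. Write $R^j(c,c')$ for the term of cohomological degree
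$j$, and $R^{\ge j}(c,c')$ for the subcomplex of terms of cohomological degree $\ge j$.
Let $\tilde R$ be the dg category with objects $(c,i)$, $i\in\Z$, and morphisms
$$\tilde R\big((c,i),(c',i')\big)=R^{\ge i-i'}(c,c').$$
The identity of $c$ gives maps $t:(c,i-1)\to(c,i)$. The module $\colim_{i'}(c',i')$ has
value $R(c,c')$ at $(c,i)$. So it inverts the maps $t$, and it is the localization of
$(c',0)$ at these maps. Therefore we have an exact sequence of $G$-categories
$$\mathcal K\to\Perf\tilde R\to\Perf R,$$
where $\mathcal K$ is generated by the cofibers of the maps $t$.

The objects $e(c,i)=\Sigma^{-i}(c,i)$ generate $\Perf\tilde R$. Their mapping complexes
$\Sigma^{i-i'}R^{\ge i-i'}(c,c')$ are degreewise free and lie in homological degrees
$\le0$. So $W(\Perf\tilde R)=0$ by Step 1. The objects
$z(c,i)=\Sigma^{-i}\cofib\big((c,i-1)\to(c,i)\big)$ generate $\mathcal K$, and
$\map(e(c,i),z(c',i'))$ is the group $R^{i-i'}(c,c')$ placed in degree $0$. As $z(c,i)$ is
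an extension of $e(c,i-1)$ by $e(c,i)$, the objects $z(c,i)$ have discrete mapping
spectra. So $W(\mathcal K)=0$ by FJC, and $W(\cC)=0$.
\end{proof}

\begin{cor}\label{connective}
Let $G$ be any group satisfying FJC. If $\cC$ is generated by a $G$-invariant set of
objects with connective mapping spectra, then $W(\cC)=0$.
\end{cor}

\begin{proof}
Consider the $n$-cube of $G$-categories $I\mapsto\cC\otimes\Perf(\Z^{\otimes I})$. Each
$\cC_{hH}$ is a filtered union of categories $\Perf A$ with $A$ connective. By Proposition
\ref{known} (6), applying $K((-)_{hH})$ to the cube gives an $n$-connective total fiber.
Colimits preserve connectivity, so the same is true when we apply $W$. The vertices with
$I\neq\emptyset$ are $\Z$-linear, so by Proposition \ref{linear} this last total fiber is
$W(\cC)$. Since $n$ is arbitrary, $W(\cC)=0$.
\end{proof}

\begin{prop}\label{heart}
Suppose that $G$ has a $d$-dimensional classifying space for proper actions and that its
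finite subgroups have bounded order. Assume that $G$ satisfies FJC, and that $N_G(L)/L$
satisfies \FJh{} for every finite $L\ne1$. Let $\cT$ be a $G$-category with an invariant
bounded $t$-structure, and let $X$ be the $m$-skeleton of $\Evc G$. Then
$\pi_jW_X(\cT)\to\pi_jW(\cT)$ is zero for $j>d+m+1$.
\end{prop}

To prove this we first enlarge the categories $\cT_{hH}$. For torsion-free $G$ nothing
changes, and Lemma \ref{tate} is not needed.

For a $G$-set $S$, let $\cT(S)$ be the colimit of $\Ind\cT$ over the action groupoid of
$S$, formed among presentable categories. Thus $\cT(G/H)=(\Ind\cT)^{hH}$. A map $p$ of
$G$-sets gives a functor $p_!$ with right adjoint $p^*$. For finite $L$, the subcategory
$\cT^{hL}\subset\cT(G/L)$ has a bounded $t$-structure. Induction and restriction between
finite subgroups preserve these subcategories, are $t$-exact, and are adjoint on both
sides. Let $\cT_k(S)\subset\cT(S)$ be the thick subcategory generated by the objects
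$$p_!a,\qquad p:G/L\to S,\quad |L|\le k,\quad a\in\cT^{hL}.$$
Then $\cT_1(G/H)=\cT_{hH}$. For large $k$ the functor $\cT_k$ does not depend on $k$, and
we call it $\cT_{\fin}$.

Let $p:G/L\to S$ and $p':G/L'\to S$, with $L$ and $L'$ finite. Let $O$ run over the orbits
of $G/L\times_SG/L'$, with projections $q_O$ and $q'_O$. For $a\in\cT^{hL}$ and
$b\in\cT^{hL'}$ we have
\begin{equation}\label{mackey}
\map(p_!a,p'_!b)\simeq\bigoplus_O\map\big(a,\,q_{O!}(q'_O)^*b\big)
\simeq\bigoplus_O\map\big(q_O^*a,\,(q'_O)^*b\big).
\end{equation}
This follows from the double coset formula for $p^*p'_!b$. The sum can be moved outside
because its terms are uniformly bounded above, and homotopy fixed points for a finite
group commute with such sums.

\begin{lem}\label{tate}
The map $W(\cT)\to W(K\cT_{\fin})$ is an equivalence.
\end{lem}

\begin{proof}
Fix $k\ge2$, and let $Q(S)$ be the idempotent completion of $\cT_k(S)/\cT_{k-1}(S)$. It
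suffices to show that $W(KQ)=0$.

Let $|L'|=k$. Write the classifying space for the proper subgroups of $L'$ as a union of
finite $L'$-complexes $Y_i$. For $b\in\cT^{hL'}$ put $b_i=\cofib(Y_{i+}\otimes b\to b)$.
The fiber of $p'_!b\to p'_!b_i$ lies in $\cT_{k-1}(S)$. Now replace $b$ by $b_i$ in
\eqref{mackey} and take the colimit over $i$. The summand of $O$ disappears unless $q'_O$
is bijective, because $\bigcup Y_i$ is equivariantly contractible for every proper
subgroup of $L'$.

If $|L|<k$, no summand is left. So the ind-object $(p'_!b_i)_i$ is the localization of
$p'_!b$ away from $\cT_{k-1}(S)$, and our colimit computes mapping spectra in $Q(S)$. If
$|L|=k$, the remaining orbits correspond to the isomorphisms $w:G/L\to G/L'$ with $p'w=p$.
The case $S=G/L'$ shows that the summand of $w$ is the mapping spectrum from $w_!a$ to $b$
in $Q(G/L')$. By Proposition \ref{known} (1), the natural functor
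$$\bigoplus_{(L),\ |L|=k}\ \colim_{S^L/\!/(N_G(L)/L)}Q(G/L)\longrightarrow Q(S)$$
is therefore fully faithful. Here the sum runs over conjugacy classes, and the colimit is
over the action groupoid. The image generates, so the functor is an equivalence.

Consequently $W(KQ)$ is the sum of the cofibers of the assembly maps for the groups
$N_G(L)/L$, with coefficients $Q(G/L)$ and spaces $(\Evc G)^L$. The last space is a model
for $\Evc(N_G(L)/L)$. So these cofibers vanish by assumption.
\end{proof}

Let $\cS$ be the heart of $\cT$ and put $\cD=D^b(\cS)$. This is a $\Z$-linear
$G$-category with an invariant bounded $t$-structure. Proposition \ref{known} (5) gives an
equivariant functor $\rho:\cD\to\cT$.

\begin{lem}\label{bounded}
For every subgroup $H$, the cofiber of $K\cD_{\fin}(G/H)\to K\cT_{\fin}(G/H)$ has no
homotopy in degrees $>d$.
\end{lem}

\begin{proof}
We use only that there is a $d$-dimensional classifying space $Y$ for proper actions. This
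passes to subgroups, so we may assume $H=G$. Put $\cM(S)=\Ind\cD_{\fin}(S)$ and
$\cM=\cM(\pt)$. The functors $p_!$ extend to these categories. They have continuous right
adjoints, which we again call $p^*$. For maps between orbits with finite stabilizers,
$p^*$ extends the usual restriction. Formula \eqref{mackey} says that the double coset
formula $p^*p'_!\simeq\bigoplus_Oq_{O!}(q'_O)^*$ still holds.

Let $S_0$ be the disjoint union of all $G/L$ with $L$ finite, and put $\cN=\cM(S_0)$. Its
compact objects form $\bigoplus_L\cD^{hL}$, which has a bounded $t$-structure. Let
$F\dashv U$ be the adjunction given by $S_0\to\pt$. The image of $F$ generates, so $U$ is
conservative. The double coset formula shows that $UF$ preserves $\cN_{\le0}$. Thus $\cM$
is a category over $\cN$.

We claim that $\cM$ has dimension $\le d$. For a $G$-set $S$ with finite stabilizers and
projection $p:S\to\pt$, put $S\otimes x=p_!p^*x$. This is functorial in $S$, preserves
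disjoint unions and maps naturally to $x$. Extend it by colimits to proper $G$-CW
complexes. For $p':G/L\to\pt$, the double coset formula gives a natural equivalence
$S\otimes p'_!b\simeq p'_!(S\otimes b)$. On the right we use the same construction for the
group $L$. Since $Y$ is $L$-equivariantly contractible, $Y\otimes x\to x$ is an equivalence
for the generators $x=p'_!b$, and hence for all $x$. The skeleta of $Y$ now filter
$\id_{\cM}$, and the $i$-th quotient is a sum of functors $\Sigma^i(G/L\otimes-)$. Such a
sum has the form $FV_i$ with $V_i$ of degree $\le i\le d$. This proves the claim.

The functor $\cD^{hL}\to\cT^{hL}$ is an equivalence on hearts, so its image generates.
Hence $\Ind\cT_{\fin}(\pt)=\Mod B$ for a monad $B$ on $\cM$, and similarly
$\Ind\cT_{\fin}(S_0)=\Mod B_0$ for a monad $B_0$ on $\cN$. The functor $\rho$ commutes with
$F$, so its right adjoint commutes with $U$. By the double coset formula $\rho$ itself also
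commutes with $U$. So $U\bar B\simeq\bar B_0U$.

For $s,s'$ in the heart of $\cD^{hL}$, the spectrum $\map(s,\bar B_0s')$ is the homotopy
fixed point spectrum of the cofiber in Proposition \ref{known} (5). So it has homotopy only
in degrees $\le-2$. Every object of $\cN_{\le0}$ is a filtered colimit of finite extensions
of objects $\Sigma^{-i}s'$ with $i\ge0$. It follows that $\bar B_0$ has degree $\le-2$. Thus
$B$ is $2$-coconnective, and Proposition \ref{devissage} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{heart}]
Let $\Psi$ be the cofiber of $K\cD_{\fin}\to K\cT_{\fin}$. By Lemma \ref{bounded} its values
lie in degrees $\le d$. Since $X$ has dimension $\le m$, the spectrum $W_X(\Psi)$ lies in
degrees $\le d+m+1$. So for $j>d+m+1$, the image of any class of $\pi_jW_X(\cT)$ in
$\pi_jW_X(K\cT_{\fin})$ lifts to $\pi_jW_X(K\cD_{\fin})$. By Lemma \ref{tate} for $\cD$ and
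Proposition \ref{linear}, we have $W(K\cD_{\fin})\simeq W(\cD)=0$. Therefore the class
vanishes in $W(K\cT_{\fin})$, and this is $W(\cT)$ by Lemma \ref{tate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
We use induction on the largest order of a finite subgroup. Let $L\ne1$ be finite. The group
$N_G(L)/L$ acts on the $L$-fixed set of the classifying space for proper actions of $G$, and
this is a finite dimensional model for it. For a finite subgroup $L'/L$, the quotient of its
normalizer by $L'/L$ is a subgroup of $N_G(L')/L'$, so it satisfies FJC. Hence $N_G(L)/L$
satisfies \FJh{} by induction, and Proposition \ref{heart} applies to $G$.

Let $\cC$ be a $G$-category and let $\xi\in\pi_jW(\cC)$. For some $m$ the class $\xi$ comes
from $\pi_jW_X(\cC)$, where $X$ is the $m$-skeleton of $\Evc G$. By Proposition \ref{known}
(2), replacing $\cC$ by $\Calk\cC$ raises $j$ by one and leaves $m$ unchanged. So we may
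assume $j>d+m+2$.

Take the sequence $\cT\to\cP\to\cC$ of Lemma \ref{acyclic}. By Corollary \ref{connective} we
have $W(\cP)=0$, so the boundary map $\partial:\pi_jW(\cC)\to\pi_{j-1}W(\cT)$ is an
isomorphism. The class $\partial\xi$ comes from $\pi_{j-1}W_X(\cT)$, so it is zero by
Proposition \ref{heart}. Thus $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $G$ has finite cohomological dimension, it is torsion-free and acts freely on a finite
dimensional contractible complex. So Theorem \ref{general} applies. Suppose instead that $G$
satisfies FJCw and has a finite index subgroup $G_0$ of finite cohomological dimension. Then
its finite subgroups have order at most $[G:G_0]$. Serre's construction gives a finite
dimensional classifying space for proper actions \cite[Chapter VIII]{Br}. Each $N_G(L)/L$
contains $N_G(L)\cap G_0$ with finite index, so it satisfies FJC by Proposition \ref{known}
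(3). Again Theorem \ref{general} applies.

In both cases $G$ satisfies \FJh. Let $N$ be the cofiber of the assembly map for $\cC$ and the
universal invariant $\mathcal U$. If $\cD$ carries the trivial action, then
$(\cC\otimes\cD)_{hH}\simeq\cC_{hH}\otimes\cD$, and so
$$\map(\mathbf 1,N\otimes\mathcal U(\cD))\simeq W(\cC\otimes\cD)=0 .$$
By Proposition \ref{known} (7) we get $N=0$. Every finitary localizing invariant is the
composite of $\mathcal U$ with a continuous functor, so its assembly map is an equivalence too.
\end{proof}

\end{document}
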